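\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\capp{\mathrm{cap}_E}
\def\HZ{c_{\mathrm{HZ}}}
\def\HF{\mathrm{HF}}
\def\vol{\mathrm{vol}}
\def\diam{\mathrm{diam}}
\def\FR{\mathrm{FillRad}}
\def\hocolim{\operatorname{hocolim}}

\begin{document}

\title{Equivariant capacity and short closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C22; Secondary: 53C23, 53D40, 37J46}

\begin{abstract}
We prove that Gromov's inequality $|\gamma|\le C\,\vol^{1/n}$ for the shortest closed geodesic holds in every conformal class on every closed manifold. For arbitrary metrics we prove it with a constant which depends only on the dimension and on how much short loops must be stretched in order to be contracted. We also prove that, for $n\ge3$, Viterbo's inequality between Hofer--Zehnder capacity and volume holds up to a dimensional constant for all bounded sublevel sets of Hamiltonians $|p|^2/2+V(q)$ on $\R^{2n}$, with no convexity assumption. This is a symplectic analogue of the Cwikel--Lieb--Rozenblum inequality, and the Fefferman--Phong refinement holds as well. All these results follow from a quantitative, fiberwise form of Goodwillie's theorem on free loop spaces.
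\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge 2$. A \textit{closed geodesic} on $M$ is a nonconstant periodic geodesic. The length of a path $\gamma$ is written $|\gamma|$.

Two invariants of $M$ enter the main theorem. For $\ell>0$, the \textit{filling length} $\varphi(\ell)\in[\ell,\infty]$ is the infimum of all $S$ such that every loop of length at most $\ell$ can be contracted, keeping its base point fixed, through loops of length at most $S$. When $M$ is oriented, the \textit{filling radius} $\FR(M)$ is the infimum of all $r$ such that $[M]$ vanishes in the rational homology of the $r$-neighborhood of $M$ in $C^0(M)$. Here $M$ is embedded by $x\mapsto \mathrm{dist}(x,\cdot)$. Gromov \cite{Gr83} proved that
\begin{equation}\label{eq:gromov}
\FR(M)< a_n\vol(M)^{1/n}
\end{equation}
for some $a_n$ depending only on $n$.

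\begin{thm}\label{thm:main}
Let $M$ be oriented, let $r>\FR(M)$, and suppose that $\varphi(6r)<\infty$. Then $M$ has a contractible closed geodesic $\gamma$ of Morse index at most $n+1$ such that
\[
|\gamma|\le C_n\,\varphi(6r),
\]
where $C_n$ depends only on $n$.
\end{thm}

For instance, if $\varphi(\ell)\le K\ell$ for $\ell=6a_n\vol(M)^{1/n}$, then $|\gamma|\le 6a_nC_nK\vol(M)^{1/n}$. Neither curvature nor diameter is involved. In the next two theorems nothing at all is assumed about loops.

\begin{thm}\label{thm:conformal}
Let $(M,g_0)$ be a closed Riemannian manifold of dimension $n\ge3$. There exists $C>0$ such that every metric $g$ conformal to $g_0$ has a closed geodesic $\gamma$ with
\[
|\gamma|_g\le C\,\vol(M,g)^{1/n}.
\]
\end{thm}

We write $\HZ$ for the Hofer--Zehnder capacity. For a compactly supported continuous function $\rho\ge0$ on $\R^n$, put
\[
U_\rho:=\bigl\{(q,p)\in\R^{2n}\bigm| |p|<\rho(q)\bigr\},\qquad
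\|\rho\|_s:=\sup_{x\in\R^n,\,r>0}\Bigl(r^{s-n}\int_{B(x,r)}\rho^s\Bigr)^{1/s}.
\]
Note that $\|\rho\|_n$ is the $L^n$ norm.

\begin{thm}\label{thm:mechanical}
Let $n\ge3$ and $2<s\le n$. Then $\HZ(U_\rho)\le C_{n,s}\|\rho\|_s$, where $C_{n,s}$ depends only on $n$ and $s$. In particular
\[
\HZ(U_\rho)^n\le C'_n\,\vol(U_\rho).
\]
Moreover, let $V\in C^\infty(\R^n)$, and let $E$ be a regular value such that $\{V\le E\}$ is compact and nonempty. Then $\ddot q+\nabla V(q)=0$ has a nonconstant periodic solution of energy $E$ whose action satisfies
\[
\oint|\dot q|^2dt\le C''_n\Bigl(\int_{\R^n}(E-V)_+^{n/2}\,dq\Bigr)^{1/n}.
\]
\end{thm}

\begin{rem}
Gromov \cite{Gr83} asked whether the length of the shortest closed geodesic is bounded by a constant times $\vol(M)^{1/n}$, and proved this for essential manifolds. Croke \cite{Cr} proved it for $S^2$, so that theorem \ref{thm:conformal} is known for $n=2$. Treibergs \cite{Tr} and Croke \cite{Cr} proved it for convex hypersurfaces. See \cite{DH} for a recent account.

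On general manifolds, volume bounds are available for weaker objects, namely geodesic loops \cite{Sa} and stationary nets \cite{NR04}. The closest predecessor of theorem \ref{thm:main} is due to Nabutovsky and Rotman \cite{NR13}. Their results bound the shortest closed geodesic in terms of $\varphi(2\,\diam M)$. Theorem \ref{thm:main} replaces the diameter by the filling radius, much as Irie \cite{Ir} replaced the diameter and the volume of a billiard table by its inradius. We do not settle Gromov's question for arbitrary metrics. Theorem \ref{thm:main} shows that the inequality can fail only through short loops which are expensive to contract.
\end{rem}

\begin{rem}
Viterbo \cite{Vi00} bounded the capacity by the volume for convex sets and for the phase spaces of billiards. The latter correspond to indicator functions $\rho$. For convex sets the optimal order of the constant was found in \cite{AMO}, while Viterbo's conjectured sharp constant is incorrect \cite{HO}. For star-shaped domains no inequality $\HZ^n\le C\,\vol$ holds \cite{ABHS}.

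The sets $U_\rho$ need not be convex or even contractible. Their displacement energy is not controlled by their volume (remark \ref{rem:displacement}), so theorem \ref{thm:mechanical} cannot be obtained by displacing them.

Theorem \ref{thm:mechanical} has a well-known quantum counterpart. For $n\ge 3$, the operator $-\hbar^2\Delta-\rho^2$ has no negative spectrum when $\|\rho\|_s$ is a sufficiently small multiple of $\hbar$. For $s=n$ this is a case of the Cwikel--Lieb--Rozenblum inequality, and for $2<s\le n$ it is the theorem of Fefferman and Phong; see \cite{Fe}.
\end{rem}

The proofs rest on an invariant $\capp(M,z)$ of a class $z\in H_j(M;\Q)$. It is the length at which $z$, regarded as a family of constant loops, dies in the $S^1$-equivariant homology of the free loop space (definition \ref{defn:cap}). We establish the following properties.
\begin{enumerate}
\item[(A)] If $z$ bounds in a simplicial complex whose triangles can be filled in $M$ by loops of length at most $S$, then $\capp(M,z)\le C_jS$.
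\item[(B)] If $z\neq0$ and $\capp(M,z)$ is finite, then it is the length of a closed geodesic. For spin $M$, $\capp(M,[M])$ bounds the Hofer--Zehnder capacity of the unit disc cotangent bundle.
\end{enumerate}
The point of (A) is that the simplices of dimension three and higher need not be filled in $M$ at all.

Section 2 collects the topological tools. In section 3 we define $\capp$ and prove (A) and (B); the central result is theorem \ref{thm:vanishing}. In section 4 we construct the complexes to which (A) is applied. Section 5 deduces the theorems above.

\section{Equivariant homology of loop spaces}

Homology is taken with rational coefficients throughout. Spaces of paths carry the compact-open topology. Products of paths are read from left to right.

\subsection{Goodwillie's theorem}
For a space $X$, let $\Lambda X$ be the space of contractible free loops, with $S^1$ acting by rotation. For an $S^1$-space $Z$, put $Z_{hS^1}:=Z\times_{S^1}ES^1$ and $H^{S^1}_*(Z):=H_*(Z_{hS^1})$. Let $B:=BS^1$, and let $u\in H^2(B)$ be a generator. It acts by cap product on the homology of every space over $B$. Put
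\[
K_q(X):=\ker\bigl(H_q^{S^1}(\Lambda X)\to H_q(B)\bigr).
\]

\begin{thm}[Goodwillie]\label{thm:goodwillie}
Let $X$ be a simply connected finite complex. For each $q$, the map $u^k:K_{q+2k}(X)\to K_q(X)$ vanishes when $k$ is large.
\end{thm}

Indeed, by \cite[section V.3]{Go}, the periodic equivariant homology of a free loop space is rationally invariant under $2$-connected maps. Applied to $X\to\mathrm{pt}$, this gives $\varprojlim_kK_{q+2k}(X)=0$. The groups $K_q(X)$ are finite dimensional, so this is equivalent to the statement above.

\subsection{Depth of filtered spaces}
Let $(Z^\ell)_{\ell\ge0}$ be an increasing family of subspaces of $Z$. We say that $Z$ has \textit{depth at most $c$ in degrees $\le i$} if
\[
H_q(Z,Z^\ell)\to H_q(Z,Z^{\ell+c})
\]
vanishes for all $q\le i$ and $\ell\ge0$.

\begin{lem}\label{lem:ss}
Let $E(\ell)$ be first quadrant homology spectral sequences converging to $H_*(Z,Z^\ell)$, naturally in $\ell$. Let $i\ge-1$, and suppose that $E^1_{pq}(\ell)\to E^1_{pq}(\ell+c)$ vanishes for all $p$, $\ell$ and $q\le i$.
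\begin{enumerate}
\item[(1)] $Z$ has depth at most $(i+1)c$ in degrees $\le i$.
\item[(2)] If $H_*(Z,Z^\ell)=0$ for all $\ell$, then $E^2_{0,i+1}(\ell)\to E^2_{0,i+1}\bigl(\ell+(i+1)c\bigr)$ vanishes.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $q\le i$, the filtration of $H_q(Z,Z^\ell)$ has at most $i+1$ steps. Increasing $\ell$ by $c$ lowers the filtration by one.

(2) Every element of $E^2_{0,i+1}$ becomes zero on the page $E^{i+3}$. Suppose that an element is zero in $E^{m+1}(\ell)$, where $2\le m\le i+2$. Then in $E^m(\ell)$ it equals $d^mw$ for some $w\in E^m_{m,i+2-m}(\ell)$. Since $i+2-m\le i$, the image of $w$ in $E^m(\ell+c)$ is zero. So our element is zero in $E^m(\ell+c)$. Apply this for $m=i+2,\dots,2$.
\end{proof}

\section{Capacity via equivariant homology}

Let $M$ be a closed Riemannian manifold. Let $\Lambda^\ell M\subset\Lambda M$ consist of the loops of length at most $\ell$. The inclusion of constant loops induces
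\[
\iota^\ell:H_j(M)\to H_j(\Lambda^\ell M)\to H^{S^1}_j(\Lambda^\ell M).
\]

\begin{defn}\label{defn:cap}
For $z\in H_j(M)$, put
\[
\capp(M,z):=\inf\{\ell\ge0\mid\iota^\ell z=0\}\in[0,\infty].
\]
When $M$ is oriented, put $\capp(M):=\capp(M,[M])$.
\end{defn}

This section proves three results. The first two make up (B), and the third is (A).

\begin{thm}\label{thm:geodesic}
If $0\ne z\in H_j(M)$ and $\capp(M,z)<\infty$, then $\capp(M,z)$ is the length of a contractible closed geodesic of Morse index at most $j+1$.
\end{thm}

\begin{thm}\label{thm:HZ}
If $M$ is spin, then $\HZ(D^*M)\le\capp(M)$, where $D^*M:=\{(q,p)\in T^*M\mid |p|<1\}$.
\end{thm}

We write $R^{(k)}$ for the $k$-skeleton of a simplicial complex $R$. A \textit{segment} is a straight segment $[x,y]$ contained in a closed simplex.

\begin{thm}\label{thm:vanishing}
Let $R$ be a finite simplicial complex with totally ordered vertices, $T\subset R$ a subcomplex, and $F:T\cup R^{(1)}\to M$ a Lipschitz map. Suppose that $S>0$ satisfies the following.
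\begin{enumerate}
\item[(i)] $F$ sends each segment in a simplex of $T\cup R^{(1)}$ to a path of length at most $S$.
\item[(ii)] $F$ sends the boundary of each triangle of $R$, based at its first vertex, to a loop which is contractible through based loops of length at most $S$.
\end{enumerate}
Then every $z\in\ker\bigl(H_j(T)\to H_j(R)\bigr)$ satisfies $\capp(M,F_*z)\le C_jS$, where $C_j$ depends only on $j$.
\end{thm}

Theorem \ref{thm:geodesic} is standard Morse theory. Theorem \ref{thm:HZ} is essentially due to Frauenfelder and Pajitnov \cite{FP}; we give the argument in order to record the constant. Goodwillie's theorem was brought into symplectic geometry by Viterbo \cite{Vi97}. In \cite{Vi97} and \cite{FP} it is applied to $M$ itself, which gives no geometric estimate. The new step in theorem \ref{thm:vanishing} is to apply it simultaneously over all simplices of $R$.

\subsection{Proof of theorem \ref{thm:geodesic}}
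A compact family of loops can be deformed into a family of geodesic polygons without increasing lengths. Hence the usual Morse theory of closed geodesics describes the weak homotopy types of the spaces $\Lambda^\ell M$.

Put $b:=\capp(M,z)$. For small $\ell$, the inclusion $M\to\Lambda^\ell M$ is a weak equivalence, so $\iota^\ell$ is injective. Thus $b>0$.

Suppose that all contractible closed geodesics of length $b$ have index at least $j+2$. By compactness and lower semicontinuity of the index, the same holds for lengths in some interval $[b-\varepsilon,b+\varepsilon]$. We may assume that its endpoints are not lengths of closed geodesics. Then the pair $(\Lambda^{b+\varepsilon}M,\Lambda^{b-\varepsilon}M)$ is $(j+1)$-connected (see \cite[\S22]{Mi} for degenerate critical points). Its equivariant homology therefore vanishes in degree $j+1$. So $H_j^{S^1}(\Lambda^{b-\varepsilon}M)\to H_j^{S^1}(\Lambda^{b+\varepsilon}M)$ is injective, which contradicts the definition of $b$. \qed

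\subsection{Proof of theorem \ref{thm:HZ}}
Recall that $\HZ(U)$ is the supremum of $\max H$ over all \textit{admissible} $H$. These are the functions $0\le H\in C_c^\infty(U)$ which equal $\max H$ on a nonempty open set and have no nonconstant periodic orbit of period at most $1$.

Let $G$ be an autonomous Hamiltonian on $T^*M$ which equals $a|p|+\mathrm{const}$ at infinity, where $a>0$ is not the length of a closed geodesic. Let $\HF^{S^1}(G)$ be the equivariant Floer homology of its contractible orbits \cite{Vi99,BO}. The action of an orbit is $\oint(p\,dq-G\,dt)$. We write $\HF^{S^1}_{>c}(G)$ for the homology of the quotient complex generated by orbits of action greater than $c$.

We use Viterbo's isomorphism \cite{Vi96} (see also \cite{We,Ab,FP}): for spin $M$,
\[
\HF^{S^1}(G)\cong H^{S^1}_*(\Lambda^aM).
\]
It intertwines continuation maps with inclusions, and it is compatible with the natural maps from nonequivariant homology. Let $e(G)$ correspond to $\iota^a[M]$. When $G$ is small, its Floer homology is $H_*(\overline{D^*M},\partial \overline{D^*M})$, and $e(G)$ is the image of the fundamental class.

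Suppose that $H$ is admissible on $D^*M$ and $\max H>\capp(M)$. Choose $a$ as above and a regular value $c$ of $H$ such that
\[
\capp(M)<a<c<\max H.
\]
Let $h$ be a smooth convex function which vanishes on $[0,1]$ and has slope $a$ on $[1+\eta,\infty)$, where $(1+\eta)a<c$. Take $\delta\in(0,1)$ such that $\delta a$ is less than the length of every closed geodesic. Put
\[
G:=-H+h(|p|),\qquad G':=-H+\delta h(|p|).
\]
Since $a>\capp(M)$, we have $e(G)=0$.

For $0<t\le1$, all $1$-periodic orbits of $tG'$ are constant, and none has action $tc$. Hence continuation identifies the maps $\HF^{S^1}(tG')\to\HF^{S^1}_{>tc}(tG')$ for all these $t$. For small $t$, the target is
\[
H_*(\{H\ge c\},\{H=c\})\otimes H_*(B),
\]
and $e(tG')$ goes to the fundamental class of $\{H\ge c\}$. Therefore $e(G')$ has nonzero image in $\HF^{S^1}_{>c}(G')$.

The orbits of $G$ and $G'$ in $\{|p|\ge1\}$ have action at most $(1+\eta)a<c$. So the two Hamiltonians have the same orbits of action greater than $c$, and the monotone homotopy from $G'$ to $G$ is constant near these orbits. After the usual small perturbation, the continuation map between the quotient complexes is triangular with respect to the action, with the identity on the diagonal. Thus $\HF^{S^1}_{>c}(G')\to\HF^{S^1}_{>c}(G)$ is an isomorphism. It follows that $e(G)\ne0$, a contradiction. \qed

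\subsection{Proof of theorem \ref{thm:vanishing}}
Put $Y:=T\cup R^{(2)}$. We begin by extending $F$.

\begin{lem}\label{lem:extension}
$F$ extends to a Lipschitz map $Y\to M$ with the following property. Each segment which joins the first vertex of a simplex of $Y$ to a point of that simplex is sent to a path of length at most $4S$.
\end{lem}

\begin{proof}
Only triangles $v_0<v_1<v_2$ outside $T$ need attention. Let $e_{01},e_{12},e_{02}$ be the images of the sides, parametrized by $[0,1]$. By (ii), their total length is at most $S$. Creating a backtrack and then using (ii), we obtain
\[
e_{01}\simeq(e_{01}e_{12}e_{02}^{-1})\,e_{02}e_{12}^{-1}\simeq e_{02}e_{12}^{-1}
\]
through paths $(h_t)_{0\le t\le1}$ of length at most $2S$.

For $t\le1/2$, let $c_t$ be $h_{2t}$ followed by $e_{12}|_{[0,t]}$. For $t\ge1/2$, let $c_t$ run along $e_{02}$, back along $e_{12}$ to $e_{12}(2t-1)$, and forward to $e_{12}(t)$. Then $c_t$ joins $F(v_0)$ to $e_{12}(t)$, and $|c_t|\le3S$. After reparametrization, $c_0=e_{01}$ and $c_1=e_{02}$. Map the segments from $v_0$ to the opposite side by the paths $c_t$. The usual approximation by geodesic polygons, relative to the boundary, makes this extension Lipschitz with an arbitrarily small increase of these lengths.
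\end{proof}

Rescale the metric so that $4S=1$. From now on, the \textit{length} of a path in $Y$ means the length of its image under $F$. For a closed simplex $\sigma$ of $R$, put
\[
X_\sigma:=Y\cap\sigma.
\]
This complex contains the $2$-skeleton of $\sigma$, so it is simply connected.

The next three lemmas show that families of loops in $X_\sigma$ can be shortened, uniformly in $\sigma$ and $F$. They are a homological version of results of Gromov \cite{Gr78} and of Nabutovsky and Rotman \cite{NR13}.

Fix $\sigma$. Write $X:=X_\sigma$, and let $o$ be the first vertex of $\sigma$. Choose a subdivision $X'$ of $X$ so fine that all segments in simplices of $X'$ have length at most $1$.

\begin{lem}\label{lem:tails}
There are paths $\tau_a$ in $X$ from $o$ to the vertices $a$ of $X'$ with the following properties. Each $\tau_a$ has length at most $2$, and $\tau_o$ is constant. For each edge $[a,b]$ of $X'$, the paths $\tau_a[a,b]$ and $\tau_b$ are homotopic with fixed endpoints through paths of length at most $4$.
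\end{lem}

\begin{proof}
Let $\eta$ be a simplex of $X$ with first vertex $v$. For $x\in\eta$, put $\tau_{\eta,x}:=[o,v][v,x]$.

Suppose that $x$ lies in a face $\eta'$ of $\eta$, with first vertex $v'$. Consider the paths
\[
[o,v][v,y][y,x]\quad(y\in[v',x]),\qquad [o,y][y,v'][v',x]\quad(y\in[v,v']).
\]
Together they form a homotopy from $\tau_{\eta,x}$ to $\tau_{\eta',x}$. The simplex spanned by $o,v,v'$ belongs to $X$. So by lemma \ref{lem:extension} each factor has length at most $1$.

Define $\tau_a:=\tau_{\eta,a}$, where $\eta$ is the smallest simplex of $X$ containing $a$. An edge $[a,b]$ of $X'$ lies in some simplex $\eta$ of $X$. The paths $\tau_{\eta,y}[y,b]$, $y\in[a,b]$, join $\tau_{\eta,a}[a,b]$ to $\tau_{\eta,b}$. Combining this with the homotopies above proves the lemma.
\end{proof}

Let $\Omega$ be the space of loops in $X$ based at $o$. All path spaces below are filtered by length.

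\begin{lem}\label{lem:based}
$\Omega$ has depth at most $c_i$ in degrees $\le i$, where $c_{-1}:=0$ and $c_i:=i(c_{i-1}+6)+5$.
\end{lem}

\begin{proof}
We argue by induction on $i$. There is nothing to prove for $i=-1$.

Let $U_a$ be the open star of a vertex $a$ of $X'$. The nonempty intersections of these stars are the contractible sets $U_\alpha:=\bigcap_{a\in\alpha}U_a$, where $\alpha$ is a simplex of $X'$. For $x\in U_a$, put $\tau_a^x:=\tau_a[a,x]$. This path depends continuously on $x$ and has length at most $3$.

Let $P$ be the space of paths in $X$ starting at $o$, and let $P_\alpha$ consist of those ending in $U_\alpha$. Fix a vertex $a$ of $\alpha$, and consider
\begin{align*}
P_\alpha\to\Omega\times U_\alpha;&\quad \gamma\mapsto\bigl(\gamma\,(\tau_a^{\gamma(1)})^{-1},\gamma(1)\bigr),\\
\Omega\times U_\alpha\to P_\alpha;&\quad(\omega,x)\mapsto\omega\,\tau_a^x.
\end{align*}
Each map increases length by at most $3$. The composite $P_\alpha\to P_\alpha$ is homotopic to the identity through maps which increase length by at most $6$. Hence $H_q(P_\alpha,P_\alpha^\ell)\to H_q(P_\alpha,P_\alpha^{\ell+c+6})$ factors through $H_q(\Omega,\Omega^{\ell+3})\to H_q(\Omega,\Omega^{\ell+3+c})$. By induction, $P_\alpha$ has depth at most $c_{i-1}+6$ in degrees $\le i-1$.

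The open cover $(P_a)_a$ gives the Mayer--Vietoris spectral sequence
\[
E^1_{pq}(\ell)=\bigoplus_{\dim\alpha=p}H_q(P_\alpha,P_\alpha^\ell)\ \Longrightarrow\ H_{p+q}(P,P^\ell).
\]
The right side is zero, because truncation of paths contracts both $P$ and $P^\ell$. Put $\ell':=\ell+i(c_{i-1}+6)$. By lemma \ref{lem:ss}-(2), the map $E^2_{0i}(\ell)\to E^2_{0i}(\ell')$ vanishes.

Let $\psi_a:P_a\to\Omega$ be the map $\gamma\mapsto\gamma\,(\tau_a^{\gamma(1)})^{-1}$. If $x\in U_a\cap U_b$, then $a,b,x$ lie in one simplex of $X'$. The paths $\tau_a[a,y][y,x]$, $y\in[a,b]$, followed by the homotopy of lemma \ref{lem:tails}, join $\tau_a^x$ to $\tau_b^x$. This homotopy is continuous in $x$, and its paths have length at most $5$. So $\psi_a$ and $\psi_b$ are homotopic on $P_a\cap P_b$ through maps which increase length by at most $5$. Consequently the maps $\psi_a$ descend to the cokernel $E^2_{0i}(\ell')$ of $d^1$. We obtain
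\[
H_i(\Omega,\Omega^\ell)\to E^2_{0i}(\ell)\xrightarrow{\ 0\ }E^2_{0i}(\ell')\to H_i(\Omega,\Omega^{\ell'+5}),
\]
where the first arrow comes from $\Omega\subset P_o$. Since $\tau_o$ is constant, the composite is the map induced by inclusion. Finally, $\ell'+5=\ell+c_i$ and $c_i\ge c_{i-1}$.
\end{proof}

\begin{lem}\label{lem:free}
$(\Lambda X)_{hS^1}$ has depth at most $(i+1)^2(c_i+12)$ in degrees $\le i$.
\end{lem}

\begin{proof}
Let $\Lambda_\alpha$ consist of the loops whose base point $x$ lies in $U_\alpha$. Conjugation by $\tau_a^x$ and by its inverse gives maps $\Lambda_\alpha\to\Omega\times U_\alpha\to\Lambda_\alpha$. Each increases length by at most $6$. As in the previous proof, $\Lambda_\alpha$ has depth at most $c_i+12$ in degrees $\le i$.

Now apply lemma \ref{lem:ss}-(1) twice. First apply it to the Mayer--Vietoris spectral sequence of the cover $(\Lambda_a)_a$ of $\Lambda X$. Then apply it to the Serre spectral sequence of the Borel construction, filtered by the cells of $B$.
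\end{proof}

We now assemble the spaces $X_\sigma$.

\begin{proof}[Proof of theorem \ref{thm:vanishing}]
Take homotopy colimits over the poset of simplices of $R$:
\[
\mathbf Y:=\hocolim X_\sigma,\quad
\mathbf L:=\hocolim(\Lambda X_\sigma)_{hS^1},\quad
\mathbf L^\ell:=\hocolim(\Lambda^\ell X_\sigma)_{hS^1}.
\]
For any diagram $(Z_\sigma)$ of spaces or of pairs, there is a natural spectral sequence \cite[chapter XII]{BK}
\begin{equation}\label{eq:BK}
E^1_{pq}=\bigoplus_{\sigma_0\subsetneq\dots\subsetneq\sigma_p}H_q(Z_{\sigma_0})\ \Longrightarrow\ H_{p+q}(\hocolim Z_\sigma).
\end{equation}

The homotopy colimit of the one-point diagram is the barycentric subdivision of $R$. So we have projections $\mathbf Y\to R$ and $\pi:\mathbf L\to R\times B$. The spaces $X_\sigma$ are subcomplexes covering $Y$, and $X_\sigma\cap X_{\sigma'}=X_{\sigma\cap\sigma'}$. Hence the natural map $\mathbf Y\to Y$ is a homotopy equivalence. Moreover $\mathbf Y\to Y\subset R$ is homotopic to the projection $\mathbf Y\to R$, by a linear homotopy inside the simplices of $R$.

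Thus $z$ determines a class $\hat z\in H_j(\mathbf Y)$ which projects to zero in $H_j(R)$. Constant loops give a map $\mathbf Y\times B\to\mathbf L^0$. Let $\beta_k\in H_{2k}(B)$ be dual to $u^k$, and let $w_k\in H_{j+2k}(\mathbf L^0)$ be the image of $\hat z\times\beta_k$. Then $u^kw_k=w_0$.

\textbf{Step 1.} We show that $w_0$ vanishes in $H_j(\mathbf L)$.

Let $H_*(\pi)$ be the relative homology of the map $\pi$. In (\ref{eq:BK}) for $H_*(\pi)$, the group $E^1_{pq}$ is a finite sum of groups $K_{q-1}(X_\sigma)$. The action of $u$ preserves the filtration and induces the action of $u$ on these groups. By theorem \ref{thm:goodwillie}, a large power of $u$ with values in a given degree lowers the filtration by one. The filtration has at most $\dim R+1$ steps. Composing that many such powers, we find $k$ for which
\[
u^k:H_{j+1+2k}(\pi)\to H_{j+1}(\pi)
\]
vanishes.

Since $\hat z$ dies in $R$, we have $\pi_*w_k=0$. So $w_k=\partial v$ in $H_*(\mathbf L)$ for some $v\in H_{j+1+2k}(\pi)$. Hence $w_0=\partial(u^kv)=0$ in $H_j(\mathbf L)$.

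\textbf{Step 2.} We show that $w_0$ vanishes at bounded length.

Put $c:=(j+2)^3(c_{j+1}+12)$. By lemma \ref{lem:free}, (\ref{eq:BK}) and lemma \ref{lem:ss}-(1), $\mathbf L$ has depth at most $c$ in degrees $\le j+1$. By step 1, $w_0$ is the boundary of a class in $H_{j+1}(\mathbf L,\mathbf L^0)$. That class vanishes in $H_{j+1}(\mathbf L,\mathbf L^c)$. So $w_0$ vanishes in $H_j(\mathbf L^c)$.

Finally, $F$ induces a map $\mathbf L^c\to(\Lambda^cM)_{hS^1}$ which sends $w_0$ to $\iota^cF_*z$. Undoing the rescaling, we get $\capp(M,F_*z)\le4cS$.
\end{proof}

\section{Capacity of Riemannian manifolds}

We apply theorem \ref{thm:vanishing} twice. In 4.1, $R$ is a Rips complex at a single scale, as in Gromov's filling arguments \cite{Gr83}. In 4.2, $R$ is built from Rips complexes at all dyadic scales of a background metric.

In both subsections we fix a smooth embedding $M\subset\R^N$ with Euclidean diameter less than $1$. We also fix $\delta>0$ such that the nearest point projection $\Pi$ onto $M$ is a smooth submersion on the $2\delta$-neighborhood of $M$.

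\subsection{Capacity and filling radius}

\begin{thm}\label{thm:fillrad}
If $M$ is oriented and $r>\FR(M)$, then $\capp(M)\le C_n\varphi(6r)$.
\end{thm}

\begin{proof}
Let $\varepsilon>0$ be small. Let $A\subset M$ be a finite set such that the open $\varepsilon$-balls around $A$ cover $M$. Let $R$ and $T$ be the complexes whose simplices are the subsets of $A$ of diameter less than $2r$ and $2\varepsilon$, respectively. A partition of unity subordinate to the $\varepsilon$-balls defines $\kappa:M\to T$. Put $z:=\kappa_*[M]$.

The open $r$-balls in $C^0(M)$ around $A$ cover the $(r-\varepsilon)$-neighborhood of $M$, in which $[M]$ vanishes. A partition of unity maps this neighborhood to $R$. On $M$, this map is linearly homotopic to $\kappa$, because all vertices which occur at $x\in M$ lie at distance less than $r$ from $x$. So $z$ vanishes in $H_n(R)$.

On $T$, define $F$ as the affine map to $\R^N$ followed by $\Pi$. For small $\varepsilon$, segments in $T$ go to paths of length less than $2r$, and $F\circ\kappa$ is homotopic to the identity. Thus $F_*z=[M]$. Map the remaining edges of $R$ to minimizing geodesics. The boundary of each triangle then has length at most $6r$. So theorem \ref{thm:vanishing} applies with any $S>\varphi(6r)$.
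\end{proof}

\subsection{Capacity and Morrey norms}
For a continuous function $\rho\ge0$ on $(M,g_0)$, define $\|\rho\|_s$ as in section 1, using the $g_0$-balls of radius at most $\diam(M,g_0)$.

\begin{thm}\label{thm:morrey}
Let $(M,g_0)$ be closed and simply connected, and let $s>2$. There exists $C>0$ such that
\[
\capp(M,g)\le C\|\rho\|_s
\]
for every metric $g$ and every continuous function $\rho>0$ with $g\le\rho^2g_0$.
\end{thm}

The condition $s>2$ is used only in the following lemma. The \textit{$\mu$-length} of a path is the integral of $\mu$ along it with respect to arc length.

\begin{lem}\label{lem:square}
Let $s>2$. Let $\mu\ge0$ be continuous on $Q_0=[0,1]^2$, and put $I:=\int_{Q_0}\mu^s+\int_{\partial Q_0}\mu^s$. Then $\partial Q_0$ contracts in $Q_0$ through loops based at $(0,0)$ of $\mu$-length at most $C_sI^{1/s}$.
\end{lem}

\begin{proof}
We may assume $I=1$. For a rectangle $Q\subset Q_0$ with sides parallel to the axes, let $d(Q)$ be the length of its longer side. Call $Q$ \textit{good} if its shorter side is at least $d(Q)/3$, and the integral of $\mu^s$ over each side is at most $3/d(Q)$. Thus $Q_0$ is good. Put $\theta:=1-2/s>0$. By H\"older's inequality, each side of a good rectangle has $\mu$-length at most $3d(Q)^\theta$.

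Let $Q$ be good. By Fubini's theorem there is a cut perpendicular to its longer side, at a point of the middle third, on which $\int\mu^s\le3/d(Q)$. Both pieces $Q',Q''$ are good, and each has at most $2/3$ of the area of $Q$. So a piece obtained from $Q_0$ after $k$ successive cuts satisfies $d^2\le3(2/3)^k$.

Two paths in $\partial Q$ join the lower left corner of $Q$ to the upper right corner. Let $\Phi(Q)$ be the infimum of all $S$ such that they are homotopic in $Q$, with fixed endpoints, through paths of $\mu$-length at most $S$. We can sweep across $Q'$ and $Q''$ one after the other. Meanwhile the rest of the path lies in one side of $Q$. Hence
\[
\Phi(Q)\le3d(Q)^\theta+\max\{\Phi(Q'),\Phi(Q'')\}.
\]
On the other hand, monotone paths show that $\Phi(Q)\le2d(Q)\max\mu$, which tends to zero with $d(Q)$. Iterating, we find
\[
\Phi(Q_0)\le\sum_{k\ge0}3\bigl(3(2/3)^k\bigr)^{\theta/2}.
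\]
Appending the reverse of one of the two boundary paths, and then retracting the resulting backtrack, gives the required contraction.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:morrey}]
Below, $C$ denotes various constants which depend only on $(M,g_0)$, $s$ and the fixed choices. They do not depend on $g$, $\rho$ or the large integer $J$. Distances are Euclidean; on $M$ they are comparable to those of $g_0$.

\textbf{Step 1.} We construct $R$, $T$ and $z$.

For each $i\ge0$, fix a maximal $2^{-i}$-separated set $A_i\subset M$. Then $A_0$ is a single point. Let the vertex set of $R$ be the disjoint union of $A_0,\dots,A_J$, and put $r_v:=2^{-i}$ for $v\in A_i$. The simplices of $R$ are the subsets of $A_i\sqcup A_{i+1}$ of diameter less than $2^{1-i}$, for $0\le i<J$. The simplices of $T$ are the subsets of $A_J$ of diameter less than $2^{1-J}$. By packing, each vertex lies in at most $C$ simplices.

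Partitions of unity subordinate to the $2^{-i}$-balls around $A_i$ define maps $\kappa_i:M\to R$. The maps $\kappa_i$ and $\kappa_{i+1}$ are linearly homotopic, $\kappa_0$ is constant, and $\kappa_J$ takes values in $T$. So $z:=(\kappa_J)_*[M]\in H_n(T)$ vanishes in $H_n(R)$.

\textbf{Step 2.} We define a random map $F$.

Define $f:T\cup R^{(2)}\to\R^N$ as follows. On simplices of diameter less than $\delta/2$, let $f$ be the affine extension of the inclusion of the vertices. For large $J$ this covers $T$, and the remaining edges and triangles form a finite set independent of $J$. The open $\delta/2$-neighborhood of $M$ is simply connected. So we can fix a Lipschitz extension over these edges and triangles with values in that neighborhood.

For a simplex $\sigma$, let $r_\sigma$ be the maximum of $r_v$ over its vertices. Choose independent random vectors $w_v$, uniformly distributed in the balls $B(0,\delta r_v/2)\subset\R^N$. Let $w$ be their affine extension, and put
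\[
F:=\Pi\circ(f+w).
\]
On each simplex $\sigma$, regarded as a standard simplex, $F$ is $Cr_\sigma$-Lipschitz.

Let $y$ be a point of an edge or a triangle $\sigma$. One of its barycentric coordinates is at least $1/3$. So the law of $f(y)+w(y)$ has density at most $Cr_\sigma^{-N}$, and it is supported in a ball of radius $\delta r_\sigma/2$. Hence the law of $F(y)$ on $(M,g_0)$ has density at most $Cr_\sigma^{-n}$, and it is supported in a ball of radius $Cr_\sigma$. Therefore
\begin{equation}\label{eq:expect}
\mathbb E\bigl[\,r_\sigma^s\,\rho(F(y))^s\,\bigr]\le C\|\rho\|_s^s.
\end{equation}

\textbf{Step 3.} We choose the vectors $w_v$.

For an edge $\sigma$, let $\lambda_\sigma:[0,1]\to\sigma$ be an affine parametrization. For a triangle $\sigma$ with vertices $v_0<v_1<v_2$, put
\[
\lambda_\sigma:Q_0\to\sigma;\qquad(a,b)\mapsto(1-a)v_0+a(1-b)v_1+ab\,v_2.
\]
In both cases put $\mu_\sigma:=r_\sigma\cdot\rho\circ F\circ\lambda_\sigma$. For any path $\gamma$, the $g$-length of $F\circ\lambda_\sigma\circ\gamma$ is at most $C$ times the $\mu_\sigma$-length of $\gamma$.

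Put $I_\sigma:=\int_0^1\mu_\sigma^s$ for an edge, and $I_\sigma:=\int_{Q_0}\mu_\sigma^s+\int_{\partial Q_0}\mu_\sigma^s$ for a triangle. By (\ref{eq:expect}) and Markov's inequality, the event $I_\sigma>K\|\rho\|_s^s$ has probability at most $C/K$. It depends only on the vectors $w_v$ at the vertices of $\sigma$. So it is independent of the family of all but at most $C$ of the other events.

The Lov\'asz local lemma \cite{EL} says the following. If finitely many events have probability at most $1/(4d)$, and each is independent of the family of all but at most $d$ of the others, then with positive probability none occurs. Taking $K$ to be a sufficiently large constant, we find $(w_v)_v$ such that $I_\sigma\le K\|\rho\|_s^s$ for all edges and triangles.

\textbf{Step 4.} We apply theorem \ref{thm:vanishing} to $(M,g)$.

By H\"older's inequality, $F$ sends each edge to a path of $g$-length at most $C\|\rho\|_s$. Segments in $T$ go to paths of $g$-length at most $C2^{-J}\max\rho$, which is less than $\|\rho\|_s$ for large $J$. This gives (i) with $S=C\|\rho\|_s$, and lemma \ref{lem:square} gives (ii). Finally, $F\circ\kappa_J$ moves points by at most $C2^{-J}$. So $F_*z=[M]$ for large $J$.
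\end{proof}

\begin{rem}
Theorem \ref{thm:morrey} fails for $n=s=2$, and $\capp$ is not bounded by the filling radius alone. Let $M$ be a flat cylinder of length $L$ and very small radius, closed up by two caps. Let $\ell<L/10$, and let $x_0$ lie on the middle circle. Loops which are contractible inside the cylinder have a center of mass, which is invariant under rotation of the loop. Those with center $x_0$ form a closed subset of $\Lambda^\ell M$. The local degree at $x_0$ thus defines a functional on $H_2^{S^1}(\Lambda^\ell M)$ which is nonzero on $\iota^\ell[M]$. Hence $\capp(M)\ge L/10$, although the area is arbitrarily small.
\end{rem}

\section{Short closed geodesics and periodic orbits}

Theorem \ref{thm:main} is the combination of theorems \ref{thm:fillrad} and \ref{thm:geodesic}. It has the following consequence for arbitrary metrics. A geodesic loop is called \textit{stable} if it locally minimizes length among loops with the same base point.

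\begin{cor}
Every closed Riemannian $n$-manifold has a closed geodesic or a nonconstant stable geodesic loop of length at most $C_n\vol(M)^{1/n}$.
\end{cor}

\begin{proof}
Passing to a double cover, we may assume that $M$ is oriented. Put $r:=a_n\vol(M)^{1/n}$. Length attains its minimum on each path component of the space of loops of length at most $6r$ with a given base point. A minimizer is either constant or a stable geodesic loop. If all these minimizers are constant, then $\varphi(6r)=6r$. In that case (\ref{eq:gromov}) and theorem \ref{thm:main} give a closed geodesic.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:conformal}]
We may assume that $M$ is connected. Write $g=\rho^2g_0$, so that $\|\rho\|_n=\vol(M,g)^{1/n}$. If $M$ is simply connected, apply theorem \ref{thm:morrey} with $s=n\ge3$, and then theorem \ref{thm:geodesic}.

Otherwise, fix a smooth noncontractible loop $f$. The loops $\Pi\circ(f+w)$, for $w\in B(0,\delta)\subset\R^N$, are homotopic to $f$. Their average $g$-length is at most $C\int_M\rho\le C\|\rho\|_n$. So a shortest loop in this free homotopy class is the required geodesic.
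\end{proof}

\begin{proof}[Proof of theorem \ref{thm:mechanical}]
Replacing $\rho(q)$ by $t\rho(tq)$ changes neither $\|\rho\|_s$ nor the symplectomorphism type of $U_\rho$. So we may assume that $\rho$ is supported in the unit ball. Embed $\R^n$ in the round sphere $(S^n,g_0)$ by stereographic projection, which is bi-Lipschitz on bounded sets. For each $\varepsilon>0$ there is a smooth metric $g\le(C\rho+\varepsilon)^2g_0$ on $S^n$ such that $g\ge\rho^2|dq|^2$ on $\R^n$. Then $U_\rho\subset D^*(S^n,g)$. By theorems \ref{thm:HZ} and \ref{thm:morrey},
\[
\HZ(U_\rho)\le\capp(S^n,g)\le C_{n,s}\bigl(\|\rho\|_s+\varepsilon\bigr).
\]
Letting $\varepsilon\to0$ gives the first assertion. The volume bound is the case $s=n$, because $\vol(U_\rho)$ is a dimensional constant times $\int\rho^n$.

For the last assertion, put $\rho:=\sqrt{2(E-V)_+}$. Then $\partial U_\rho$ is the energy level $E$. The symplectic form has a primitive $\lambda$ on $\R^{2n}$ which makes $\overline{U_\rho}$ a Liouville domain \cite[section 4.1]{Ir}. Let $t\in(0,1]$ be the Liouville coordinate. Let $T_0$ be the least period of a closed Reeb orbit on $\partial U_\rho$, with $T_0=\infty$ if there is none.

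Consider nonincreasing functions $h(t)$ which are constant near $0$, vanish near $1$, and satisfy $|h'|<T_0$. They are admissible on $U_\rho$, and their maxima take all values in $(0,T_0)$. Hence $T_0\le\HZ(U_\rho)\le C_{n,n}\|\rho\|_n$. A Reeb orbit of period $T_0$ is a reparametrized periodic solution of energy $E$. Since $\lambda-p\,dq$ is exact, its action is $\oint|\dot q|^2dt=\oint p\,dq=T_0$.
\end{proof}

\begin{rem}\label{rem:displacement}
In theorem \ref{thm:mechanical}, $\HZ$ cannot be replaced by the displacement energy. The following example is in the spirit of Hermann \cite{He}. Let $\rho(q)=\varepsilon/|q|$ for $e^{-1/\varepsilon}\le|q|\le1$. Extend $\rho$ by a constant inside, and cut it off in $\{1\le|q|\le2\}$. Then $\vol(U_\rho)=O(\varepsilon^{n-1})$.

The planar region $\{e^{-1/\varepsilon}<x<1,\ |y|<\varepsilon/x\}$ has area $2$. So it contains a simple closed curve $\Gamma$ enclosing area $1$. The set
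\[
\bigl\{(x\xi,y\xi)\bigm|(x,y)\in\Gamma,\ \xi\in S^{n-1}\bigr\}\subset U_\rho
\]
is a closed Lagrangian submanifold, on which the periods of $p\,dq$ form the group $\mathbb Z$. By Polterovich's theorem \cite{Po}, its displacement energy is at least $1/2$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{ABHS} Abbondandolo, A., Bramham, B., Hryniewicz, U., Salom\~ao, P.: Sharp systolic inequalities for Reeb flows on the three-sphere, Invent. Math. 211, 687--778 (2018)
\bibitem{Ab} Abouzaid, M.: Symplectic cohomology and Viterbo's theorem, in: Free loop spaces in geometry and topology, Eur. Math. Soc. (2015)
\bibitem{AMO} Artstein-Avidan, S., Milman, V., Ostrover, Y.: The M-ellipsoid, symplectic capacities and volume, Comment. Math. Helv. 83, 359--369 (2008)
\bibitem{BO} Bourgeois, F., Oancea, A.: $S^1$-equivariant symplectic homology and linearized contact homology, Int. Math. Res. Notices, 3849--3937 (2017)
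\bibitem{BK} Bousfield, A., Kan, D.: Homotopy limits, completions and localizations, Lecture Notes in Math. 304, Springer (1972)
\bibitem{Cr} Croke, C.: Area and the length of the shortest closed geodesic, J. Differential Geom. 27, 1--21 (1988)
\bibitem{DH} Dibble, J., Hoisington, J.: Area and antipodal distance in convex hypersurfaces, arXiv:2604.02667
\bibitem{EL} Erd\H{o}s, P., Lov\'asz, L.: Problems and results on 3-chromatic hypergraphs and some related questions, in: Infinite and finite sets, North-Holland, 609--627 (1975)
\bibitem{Fe} Fefferman, C.: The uncertainty principle, Bull. Amer. Math. Soc. 9, 129--206 (1983)
\bibitem{FP} Frauenfelder, U., Pajitnov, A.: Finiteness of $\pi_1$-sensitive Hofer--Zehnder capacity and equivariant loop space homology, J. Fixed Point Theory Appl. 19, 3--15 (2017)
\bibitem{Go} Goodwillie, T.: Cyclic homology, derivations, and the free loopspace, Topology 24, 187--215 (1985)
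\bibitem{Gr78} Gromov, M.: Homotopical effects of dilatation, J. Differential Geom. 13, 303--310 (1978)
\bibitem{Gr83} Gromov, M.: Filling Riemannian manifolds, J. Differential Geom. 18, 1--147 (1983)
\bibitem{HO} Haim-Kislev, P., Ostrover, Y.: A counterexample to Viterbo's conjecture, Ann. of Math. 203, 603--622 (2026)
\bibitem{He} Hermann, D.: Non-equivalence of symplectic capacities for open sets with restricted contact type boundary, preprint, Orsay (1998)
\bibitem{Ir} Irie, K.: Symplectic capacity and short periodic billiard trajectory, Math. Z. 272, 1291--1320 (2012), arXiv:1010.3170
\bibitem{Mi} Milnor, J.: Morse theory, Ann. of Math. Studies 51, Princeton (1963)
\bibitem{NR04} Nabutovsky, A., Rotman, R.: Volume, diameter and the minimal mass of a stationary 1-cycle, Geom. Funct. Anal. 14, 748--790 (2004)
\bibitem{NR13} Nabutovsky, A., Rotman, R.: Length of geodesics and quantitative Morse theory on loop spaces, Geom. Funct. Anal. 23, 367--414 (2013)
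\bibitem{Po} Polterovich, L.: Symplectic displacement energy for Lagrangian submanifolds, Ergodic Theory Dynam. Systems 13, 357--367 (1993)
\bibitem{Sa} Sabourau, S.: Global and local volume bounds and the shortest geodesic loops, Comm. Anal. Geom. 12, 1039--1053 (2004)
\bibitem{Tr} Treibergs, A.: Estimates of volume by the length of shortest closed geodesics on a convex hypersurface, Invent. Math. 80, 481--488 (1985)
\bibitem{Vi97} Viterbo, C.: Exact Lagrange submanifolds, periodic orbits and the cohomology of free loop spaces, J. Differential Geom. 47, 420--468 (1997)
\bibitem{Vi99} Viterbo, C.: Functors and computations in Floer homology with applications I, Geom. Funct. Anal. 9, 985--1033 (1999)
\bibitem{Vi96} Viterbo, C.: Functors and computations in Floer homology with applications II, arXiv:1805.01316
\bibitem{Vi00} Viterbo, C.: Metric and isoperimetric problems in symplectic geometry, J. Amer. Math. Soc. 13, 411--431 (2000)
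\bibitem{We} Weber, J.: Noncontractible periodic orbits in cotangent bundles and Floer homology, Duke Math. J. 133, 527--568 (2006)
\end{thebibliography}

\end{document}
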